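# The six operations on Nori motives in arbitrary characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the six operations on Nori motivic sheaves with rational coefficients over separated quasi-excellent schemes of finite dimension, including schemes of positive and mixed characteristic. They are compatible with Voevodsky motives and with ℓ-adic sheaves. Over an excellent scheme with a dimension function, our category is the bounded derived category of perverse Nori motives.

## 1. Introduction

### Known results

Ivorra and Morel [IM] defined perverse Nori motives in characteristic zero and constructed $f^*,f_*,f_!,f^!$ on their derived categories. Terenzi [Te] constructed the tensor product and internal Hom, completing the six operations on quasi-projective varieties over a subfield of $\mathbb C$.

Tubach [Tu] lifted these operations to ∞-categories and obtained a realization functor from Voevodsky motives. Jacobsen and Terenzi [JT] gave another proof. The most general result I know is that of Ruimy and Tubach [RT], who construct the six operations, also with integral coefficients, on quasi-excellent $\mathbb Q$-schemes of finite dimension.

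All of this work assumes characteristic zero. Over a field of positive characteristic, Ayoub [Ay23] proved that the motivic Hopf algebroid of ℓ-adic cohomology is connective. I know of no construction of the six operations on Nori motives in positive or mixed characteristic.

### New results

A *scheme* is separated, noetherian, quasi-excellent and of finite dimension. Fix a finite nonempty set $\mathbb L$ of primes and put
$$D(X)=\prod_{\ell\in\mathbb L}D^b_c(X[1/\ell],\mathbb Q_\ell).$$
The main case is $\mathbb L=\{\ell\}$ with $\ell$ invertible on $X$. With two primes, every point of every scheme is seen.

Let $\mathrm{DA}(X)$ be the ∞-category of étale motives with rational coefficients, $C(X)$ its subcategory of compact objects, and $R:C(X)\to D(X)$ the realization.

Let $\operatorname{mod}C(X)$ be the abelian category of finitely presented additive presheaves on the homotopy category of $C(X)$. The Yoneda functor $y:C(X)\to\operatorname{mod}C(X)$ is the universal homological functor. Define the Serre quotients
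$$\mathcal N(X)=\operatorname{mod}C(X)/\ker(H^0R),\qquad \mathcal M(X)=\operatorname{mod}C(X)/\ker({}^pH^0R).$$
The second requires $X$ to be excellent with a dimension function; it is the ℓ-adic form of the definition in [IM]. Write $h:C(X)\to\mathcal N(X)$ for the canonical functor, and set $\mathrm{DN}(X)=D^b(\mathcal N(X))$.

**Theorem A.**

1. *$X\mapsto \mathrm{DN}(X)$ is a contravariant functor to symmetric monoidal stable ∞-categories. The realization factors as*
$$C(X)\xrightarrow{\ \rho\ }\mathrm{DN}(X)\xrightarrow{\ \iota\ }D(X),$$
*with $\rho$ and $\iota$ symmetric monoidal and natural in $X$. The functor $\iota$ is t-exact and conservative, and $H^0\rho\cong h$.*
2. *Each $\mathrm{DN}(X)$ has internal Homs, and each morphism $f$ of finite type has functors $f_*,f_!,f^!$. On schemes of finite type over any base, $\mathrm{DN}$ is a coefficient system in the sense of [DG], hence a closed symmetric monoidal stable homotopy 2-functor. Both $\rho$ and $\iota$ commute with the six operations.*
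3. *If $X$ is excellent with a dimension function, then $\mathrm{DN}(X)$ has a perverse t-structure with heart $\mathcal M(X)$, and $D^b(\mathcal M(X))\simeq\mathrm{DN}(X)$.*

Thus the main theorem of [Te], with the ℓ-adic realization in place of the Betti realization, holds over every field and over bases such as $\mathbb Z$, $\mathbb Z_p$ and $\mathbb Z_p[[t_1,\dots,t_n]]$. In characteristic zero we recover the known operations (§7).

The geometric input is the following statement about Voevodsky motives. Extend $R$ to $\mathrm{DA}(X)\to\operatorname{Ind}D(X)$ and write $\mathcal H^nQ=H^n(RQ)$. Say that $Q$ *lies in degrees* $\ge n$ if $\mathcal H^iQ=0$ for $i<n$, and similarly for other ranges. Let $C^{\ge n}(X)$ consist of the compact motives lying in degrees $\ge n$.

**Theorem B.** *For every $Q\in\mathrm{DA}(X)$ and $n\in\mathbb Z$ there is a triangle $Q'\to Q\to Q''$ in which $Q'$ is a filtered colimit of objects of $C^{\ge n}(X)$ and $Q''$ lies in degrees $\le n-1$.*

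We do not treat integral coefficients. Outside characteristic zero, we do not claim independence of $\mathbb L$.

The proofs of Theorems A and B do not use the characteristic zero theory. Theorem B combines three older ideas: Nori's cellular filtrations, the logarithm sheaves of Beilinson [Be] and Ayoub [Ay07, §3.6], and the induction in Deligne's finiteness theorem [De]. Computing direct images by effaceability follows Nori [No] and Tubach [Tu].

## 2. Inputs and conventions

Write $\mathrm{Cons}(X)$ for the standard heart of $D(X)$. It is noetherian. A stalk at a geometric point $\bar x$ means the sum of the stalks over those $\ell\in\mathbb L$ invertible at $x$. We use the following known results.

**(I1) Motives** ([Ay14], [CD19, §§14–15], [CD16, Thm. 7.2.24]; see [RS, §2.1.2] for the ∞-categorical form of $R$). We have $\mathrm{DA}=\operatorname{Ind}C$. The categories $C$ and $D$ have the six operations for morphisms of finite type. The functor $R$ commutes with these and with all pullbacks. The functor $C$ turns cofiltered limits with affine dominant transition maps into colimits (*continuity*). For a field $k$, every object of $C(k)$ is dualizable, and $C(k)$ is invariant under purely inseparable extensions.

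**(I2) Cohomological dimension** (Gabber, [ILO, XVIII$_A$]). For $f$ of finite type, $f_*$ has finite cohomological amplitude on $D$. For open immersions into $X$, the amplitude is bounded in terms of $\dim X$.

**(I3) The Basic Lemma** ([Be, Lemma 3.3]; see also [No]). Let $V$ be an affine variety of dimension $\le r$ over an algebraically closed field, and let $Z_0\subset V$ be closed of dimension $<r$. There is a closed $Z\supset Z_0$ of dimension $<r$ with $H^i(V,Z;\mathbb Q_\ell)=0$ for $i\ne r$. One obtains $Z$ by adding a general hyperplane section to a subset independent of $\ell$. So one $Z$ works for finitely many $\ell$ different from the characteristic.

**(I4) Perverse sheaves** (Gabber, [Ga], [ILO, XV–XVII]). On an excellent scheme with dimension function $\delta$, the category $D$ has a perverse t-structure compatible with gluing. For lisse complexes on a regular scheme with unique generic point $\eta$, it is the standard t-structure shifted by $\delta(\eta)$. For an affine open immersion $j$, both $j_!$ and $j_*$ are perverse t-exact.

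We also use standard facts about ind-categories. If $T$ is stable with a bounded t-structure, then $\operatorname{Ind}T$ has a right complete t-structure, compatible with filtered colimits, with heart $\operatorname{Ind}T^\heartsuit$. In particular, a bounded below object with zero cohomology is zero. The Ind-extension of an exact functor between small stable categories has a right adjoint that preserves filtered colimits.

By construction there is a faithful exact functor $\iota:\mathcal N(X)\to\mathrm{Cons}(X)$. Hence $\mathcal N(X)$ is noetherian, and $\iota$ is faithful and exact on ind-objects. An ind-object $M$ belongs to $\mathcal N(X)$ as soon as $\iota M$ belongs to $\mathrm{Cons}(X)$. We extend $y$ and $h$ to $\mathrm{DA}(X)$ by filtered colimits.

## 3. Proof of Theorem B

Call $Q\in\mathrm{DA}(X)$ *flabby* if $\operatorname{Hom}(A,Q)=0$ for all $A\in C^{\ge1}(X)$. Flabbiness is preserved by $f_*$, by $j^*$ for an open immersion $j$, and by $i^!$ for a closed immersion $i$. Indeed, their left adjoints preserve $C^{\ge1}$.

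**Lemma 3.1.** *Every $Q$ fits in a triangle $Q'\to Q\to Q''$ with $Q'\in\operatorname{Ind}C^{\ge1}(X)$ and $Q''$ flabby.*

*Proof.* Put $Q_0=Q$. Let $Q_{m+1}$ be the cofibre of $\bigoplus A\to Q_m$, summed over all maps from objects $A$ of $C^{\ge1}(X)$. By compactness, $Q''=\operatorname{colim}Q_m$ is flabby.

The fibres $Q'_m$ of $Q\to Q_m$ satisfy $Q'_{m+1}=\operatorname{cofib}(\bigoplus A[-1]\to Q'_m)$. Since $C^{\ge1}$ consists of compact objects and is closed under extensions, induction gives $Q'_m\in\operatorname{Ind}C^{\ge1}$. Take $Q'=\operatorname{colim}Q'_m$. ∎

It therefore suffices to prove that flabby objects lie in degrees $\le0$. For a point $x\in X$, the following conditions are equivalent.

* **(a)** $(\mathcal H^nQ)_{\bar x}=0$ for all flabby $Q$ and all $n\ge1$.
* **(b)** For all $Q$ and $n$, each element of $(\mathcal H^nQ)_{\bar x}$ is in the image of some map $A\to Q$ with $A\in C^{\ge n}(X)$.

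Lemma 3.1, after a shift, shows that (a) implies (b). The converse follows from the definition of flabbiness. Call this property $W(X,x)$. It suffices to check (b) for compact $Q$.

The property $W(X,x)$ is equivalent to $W(\operatorname{Spec}\mathcal O_{X,x},x)$. To see this, spread out compact motives and maps from the local scheme to an open neighbourhood. The condition $A\in C^{\ge n}$ spreads out by constructibility. Then extend by zero to $X$.

**Lemma 3.2.** *Assume $W(X,x)$. Let $Q$ be flabby, $u\in\mathcal O_{X,x}^\times$, and $\ell\in\mathbb L$ invertible at $x$. Let $\gamma\in\operatorname{Gal}(\bar x/x)$ fix $\mu_{\ell^\infty}$ and move some $\ell$-power root of $u(x)$. Then $\gamma-1$ is surjective on the $\ell$-component of $(\mathcal H^0Q)_{\bar x}$.*

*Proof.* Shrink $X$ so that $u$ is a unit. Let $\mathbf 1\to L_1\to\mathbf 1(-1)$ be its Kummer motive. Put $L_m=\operatorname{Sym}^mL_1$, with the natural maps $L_{m-1}\to L_m$. Their cofibres lie in degree $0$. The $\ell$-adic stalk of $L_m$ is the space of polynomials of degree $\le m$ in a variable $T$, with $\gamma T=T+c$ for some $c\neq0$.

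Let $v$ be an element of the $\ell$-component. By (b), it comes from a map $A\to Q$ with $A\in C^{\ge0}(X)$. This map extends successively to all $A\otimes L_m$, because the obstructions lie in
$$\operatorname{Hom}\bigl(A\otimes(L_m/L_{m-1})[-1],\,Q\bigr)=0.$$
Thus $v$ is in the image of a $\gamma$-equivariant map from $V\otimes\mathbb Q_\ell[T]$, where $V$ is the $\ell$-component of $(\mathcal H^0A)_{\bar x}$.

It remains to see that $\gamma-1$ is surjective on $V\otimes\mathbb Q_\ell[T]$. Decompose $V$, so that either $\gamma-1$ is invertible on $V$, or $\gamma=e^N$ on $V$ with $N$ nilpotent. In the first case, filter by degree in $T$. In the second, $\gamma-1$ is the product of an invertible operator and
$$N+c\,\partial_T=e^{-NT/c}\,(c\,\partial_T)\,e^{NT/c},$$
which is surjective. ∎

We now prove $W(X,x)$ in four steps.

**Step 1: $X$ is the spectrum of a field $k$.** We may assume that $k$ is algebraically closed. Indeed, for compact $Q$, a map as in (b) over $\bar k$ descends to a finite separable extension by (I1). We then use the left adjoint of pullback along this extension, which is t-exact on realizations.

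For an affine $k$-variety $a:Z\to\operatorname{Spec}k$, put $M(Z)=(a_*\mathbf 1)^\vee$. This extends the motive functor on smooth affine varieties, and it realizes to ℓ-adic homology. Extend $M$ linearly to bounded complexes of finite sums of the presheaves $\mathbb Q[Z]$.

Every motive $Q$ is a sequential colimit of Tate twists of effective motives. Every effective motive is a filtered colimit of objects $M(U_\bullet)$, where $U_\bullet$ is a bounded complex with terms $U_b=\bigoplus_\alpha\mathbb Q[U_{b,\alpha}]$ and all $U_{b,\alpha}$ are smooth and affine. So it suffices to prove (b) for $Q=M(U_\bullet)$.

Put $m=-n$. By descending induction on the homological degree $b$, choose reduced closed subschemes $Z_{b,\alpha}\subset U_{b,\alpha}$ such that:

* $\dim Z_{b,\alpha}\le m-b$;
* $Z_{b,\alpha}$ contains the images of the $Z_{b+1,\beta}$ under the finitely many morphisms occurring in the differential;
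* $H_i(U_{b,\alpha},Z_{b,\alpha})=0$ for $i\le m-b$.

This is possible by repeated use of (I3); take the empty set when $m-b<0$.

We obtain a subcomplex $Z_\bullet\subset U_\bullet$. By Artin vanishing, $H_i(Z_{b,\alpha})=0$ for $i>m-b$. Hence $M(Z_\bullet)\in C^{\ge n}(k)$. The cofibre of $M(Z_\bullet)\to M(U_\bullet)$ lies in degrees $\le n-1$. So this map is surjective on $\mathcal H^n$.

**Step 2: $X$ is the spectrum of a discrete valuation ring, with closed point $x$.** Let $Q$ be flabby, and consider
$$i_*i^!Q\to Q\to j_*j^*Q,$$
where $i$ and $j$ are the inclusions of the closed and generic points. By Step 1, $i^!Q$ and $j^*Q$ lie in degrees $\le0$.

Fix $\ell$ invertible at $x$, and let $\Gamma$ be the inertia group. For an ℓ-adic representation $V$, we have $H^1(\Gamma,V)=V_\Gamma(-1)$ and $H^p(\Gamma,V)=0$ for $p\ge2$. Passing to filtered colimits, the only possibly nonzero stalk of $j_*j^*Q$ in positive degree is $(\mathcal H^0j^*Q)_\Gamma(-1)$. This vanishes by Lemma 3.2, applied at the generic point with $u$ a uniformizer and a suitable $\gamma\in\Gamma$.

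**Step 3: $X=\mathbb A^N_{\mathbb Z}$.** We use induction on $d=\dim\mathcal O_{X,x}$, for all $N$ at once. Steps 1 and 2 cover $d\le1$.

Let $d\ge2$. Then $x$ is not the generic point of its fibre over $\mathbb Z$. So some coordinate $t$ is algebraic at $x$ over the field generated by the others. Forgetting $t$ gives a projection $X\to S=\mathbb A_{\mathbb Z}^{N-1}$ for which $x$ is closed in its fibre. Let $s$ be the image of $x$, and $\xi$ the generic point of that fibre. The local rings at $s$ and $\xi$ have dimension $d-1$, so $W(S,s)$ and $W(X,\xi)$ hold.

Let $Q$ be flabby on $X$. Its direct image $P$ on $\mathbb P^1_S$ is flabby, and so is $\pi_*P$, where $\pi:\mathbb P^1_S\to S$ is the projection. Fix $\ell$ invertible at $x$, and let $F^q$ be the $\ell$-component of $\mathcal H^qP$ restricted to $\mathbb P^1_{\bar s}$. Proper base change for compact objects, followed by a filtered colimit, gives a spectral sequence
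$$E_2^{p,q}=H^p(\mathbb P^1_{\bar s},F^q)\Longrightarrow(\mathcal H^{p+q}\pi_*P)_{\bar s},\qquad 0\le p\le2 .$$
We have three vanishing statements.

* The abutment vanishes in positive degrees, by $W(S,s)$.
* For $q\ge1$, the generic stalk of $F^q$ vanishes, by $W(X,\xi)$. Thus $F^q$ is a union of sheaves with finite support. So $E_2^{p,q}=0$ for $p\geq 1$, and $E_2^{0,q}$ is the sum of the stalks of $F^q$ at closed points.
* By Poincaré duality, $E_2^{2,0}$ is a twist of the coinvariants of $F^0_{\bar\xi}$ under the Galois group of $k(\bar s)(t)$. It vanishes by Lemma 3.2 at $\xi$, with $u=t$.

Consequently, for $q\ge1$ the differential $E_2^{0,q}\to E_2^{2,q-1}$ has zero target. So $E_2^{0,q}$ is a quotient of the abutment, and is zero. This proves $W(X,x)$.

**Step 4: the general case.** We may assume that $X$ is affine and $Q$ is compact. By continuity, $Q$ is pulled back from an affine scheme of finite type over $\mathbb Z$. Pushing forward along a closed embedding, we can write $Q=f^*Q_0$ for some $f:X\to\mathbb A^N_{\mathbb Z}$. Pullback is t-exact on realizations and preserves stalks. Thus (b) for $Q_0$ implies (b) for $Q$.

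This proves Theorem B. ∎

## 4. The tensor product and the functor ρ

Call $G\in\mathrm{DA}(X)$ *good* if it lies in degree $0$. Good motives form an additive symmetric monoidal ∞-category $\mathcal G(X)$, stable under pullback.

**Proposition 4.1.** *The category $\mathcal N(X)$ has an exact symmetric tensor product, natural in $X$. The functors $\iota:\mathcal N(X)\to\mathrm{Cons}(X)$ and $h:\mathcal G(X)\to\operatorname{Ind}\mathcal N(X)$ are symmetric monoidal. Over a field, every object of $\mathcal N$ is dualizable.*

*Proof.* Day convolution gives $\operatorname{mod}C(X)$ a right exact tensor product for which $y$ is symmetric monoidal. By the Künneth formula, $\mathcal H^*$ extends to an exact symmetric monoidal functor from $\operatorname{mod}C(X)$ to graded sheaves.

Let $\mathcal N^{\rm gr}$ be the quotient by its kernel. This is the localization at the maps inverted by $\mathcal H^*$, a class stable under tensor products. So $\mathcal N^{\rm gr}$ is symmetric monoidal. Its tensor product is exact, because $\mathcal H^*$ is faithful and exact on it. Let $\mathcal N'\subset\mathcal N^{\rm gr}$ be the full tensor subcategory of objects whose realization is concentrated in degree $0$.

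Every $M\in\mathcal N^{\rm gr}$ is a quotient of some $y(A)$. By Theorem B and noetherianity, there is a map $A'\to A$, with $A'\in C^{\ge n}(X)$, that is surjective on $\mathcal H^i$ for all $i\ge n$. The image $F^nM$ of $y(A')$ in $M$ has realization $\mathcal H^{\ge n}M$. Faithfulness and exactness of $\mathcal H^*$ show that $F^nM$ is independent of choices, and is functorial and exact in $M$.

The exact functor $F^0/F^1:\mathcal N^{\rm gr}\to\mathcal N'$ kills the kernel of $\mathcal H^0$, so it factors through $\mathcal N(X)$. It is the identity on $\mathcal N'$. The maps $M\leftarrow F^0M\to F^0M/F^1M$ become invertible in $\mathcal N(X)$. Hence $\mathcal N'\to\mathcal N(X)$ is an equivalence, natural in $X$. This defines the tensor product.

The symmetric monoidal functor $y:\mathrm{DA}(X)\to\operatorname{Ind}\mathcal N^{\rm gr}$ takes $\mathcal G(X)$ into $\operatorname{Ind}\mathcal N'$. This proves the claim about $h$.

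Over a field, any $M\in\mathcal N^{\rm gr}$ is the cokernel of a map $M_1\to M_0$ of dualizable objects. Put $M'=\ker(M_0^\vee\to M_1^\vee)$. By exactness of the tensor product, evaluation induces bijections $\operatorname{Hom}(T,N\otimes M')\cong\operatorname{Hom}(T\otimes M,N)$. So $M'$ is dual to $M$. It lies in $\mathcal N'$ if $M$ does. ∎

Since pullback and tensor product are exact on $\mathcal N$, the assignment $X\mapsto\mathrm{DN}(X)$ is a functor to symmetric monoidal stable ∞-categories. The functor $\iota$ extends to a natural, symmetric monoidal, t-exact functor $\mathrm{DN}\to D$. It is conservative because it is faithful on hearts.

To construct $\rho$, let $\mathcal K$ be the free stable ∞-category on the additive ∞-category $\mathcal G=\mathcal G(X)$, formed in a larger universe. Its objects are finite iterated extensions of *cells* $G[i]$ with $G\in\mathcal G$; we call $i$ the dimension of the cell. Its mapping spectra satisfy
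$$\operatorname{map}_{\mathcal K}(G,G_1)=\tau_{\ge0}\operatorname{map}_{\mathrm{DA}}(G,G_1),$$
where $\tau_{\geq0}$ is the connective cover. Exact functors from $\mathcal K$ to a stable category correspond to additive functors from $\mathcal G$. The same holds for symmetric monoidal functors (see [Ao]).

Let $\mathrm{DA}^b(X)$ consist of the motives lying in a bounded range of degrees. The inclusion of $\mathcal G$ extends to a symmetric monoidal functor $|\cdot|:\mathcal K\to\mathrm{DA}^b(X)$. The next lemma belongs to the theory of heart structures (compare [SW]); we give a direct proof.

**Lemma 4.2.** *This functor induces an equivalence $\mathcal K/\ker|\cdot|\simeq\mathrm{DA}^b(X)$.*

*Proof.* Theorem B, with $n=-m$, gives the following.

$(*)$ If $Q$ lies in degrees $\le-m$, there are a good $G$ and a map $G[m]\to Q$ that is surjective on $\mathcal H^{-m}$.

Call a map of good motives a *cover* if it is surjective on $\mathcal H^0$. For good $G,G_1$ and $n\ge1$, each map $G\to G_1[n]$ vanishes on a cover of $G$: apply $(*)$ with $m=0$ to its fibre.

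For $K\in\mathcal K$, put
$$\Delta_K(G)=\operatorname{cofib}\bigl(\operatorname{map}_{\mathcal K}(G,K)\to\operatorname{map}_{\mathrm{DA}}(G,|K|)\bigr).$$
Induction on the number of cells of $K$ gives two facts. Every element of $\pi_*\Delta_K(G)$ vanishes on a cover of $G$. Also, $\pi_i\Delta_K(G)=0$ if all cells of $K$ have dimension $\le i$.

*Claim.* For every map $u:|K|\to Q$ in $\mathrm{DA}^b(X)$, there is a map $K\to K'$ such that $u$ extends to an equivalence $|K'|\simeq Q$.

Suppose that the cofibre $Q_1$ of $u$ lies in degrees $[a,-m]$. Choose $G[m]\to Q_1$ as in $(*)$. After replacing $G$ by a cover, the induced map $G[m-1]\to|K|$ lifts to $\mathcal K$. Replace $K$ by the cofibre of this lift, which adds one cell of dimension $m$. The map $u$ extends. Its new cofibre is $\operatorname{cofib}(G[m]\to Q_1)$, which lies in degrees $[\min(a,-m-1),-m-1]$.

Repeat with $m+1,m+2,\dots$. Eventually we reach a step $m$ at which $Q_1$ is concentrated in degree $-m$ and all cells of $K$ have dimension $\le m-1$. We can then take $G[m]=Q_1$, and no cover is needed. The resulting cofibre is zero. This proves the claim.

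Taking $K=0$ gives essential surjectivity. For a map $v:|K_1|\to|K_2|$, apply the claim to $(v,1):|K_1\oplus K_2|\to|K_2|$. It represents $v$ by a diagram $K_1\to K'\leftarrow K_2$ whose second arrow is invertible in the quotient. So the induced functor is full on homotopy categories. It is conservative by construction, and a full conservative triangulated functor is faithful. ∎

**Proof of Theorem A(1).** For $T=\mathrm{DN}(X)$ or $D(X)$, let $\widehat T$ be the bounded part of $\operatorname{Ind}T$. Objects with zero cohomology are left orthogonal to $\widehat T$. Thus $\widehat T$ is also the category of objects with bounded cohomology, modulo the tensor ideal of objects with zero cohomology. In particular, $R$ induces a symmetric monoidal functor $\mathrm{DA}^b(X)\to\widehat D(X)$.

By Proposition 4.1, $h|_{\mathcal G}$ extends to a symmetric monoidal exact functor $\tilde\rho:\mathcal K\to\widehat{\mathrm{DN}}(X)$. We have $\iota\tilde\rho\simeq R|\cdot|$, because they agree on $\mathcal G$. Since $\iota$ is conservative on $\widehat{\mathrm{DN}}(X)$, the functor $\tilde\rho$ kills $\ker|\cdot|$. Lemma 4.2 gives
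$$\rho:\mathrm{DA}^b(X)\to\widehat{\mathrm{DN}}(X),\qquad\iota\rho\simeq R .$$
Each step is given by a universal property, so $\rho$ is symmetric monoidal and natural in $X$. For compact $A$, the sheaves $\iota H^n\rho A$ are constructible. Hence $\rho A\in\mathrm{DN}(X)$.

It remains to lift the natural isomorphism $\iota hQ\cong\iota H^0\rho Q$ to $\operatorname{Ind}\mathcal N(X)$. By faithfulness, lifts are unique and natural. They exist for good $Q$. By exactness and faithfulness, existence passes to the target of a map surjective on $\mathcal H^0$, and to the source of a map injective on $\mathcal H^0$.

For $Q\in\mathrm{DA}^b(X)$, Theorem B with $n=1$ and $(*)$ give maps $Q\to Q''\leftarrow G$ with $G$ good. The first is injective and the second surjective on $\mathcal H^0$. So the lift exists for $Q$. ∎

From now on, $\rho:\mathrm{DA}(X)\to\operatorname{Ind}\mathrm{DN}(X)$ denotes the Ind-extension of $\rho|_{C(X)}$, and $\rho_*$ denotes its right adjoint.

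## 5. The six operations

### Injective objects

**Lemma 5.1.**

1. *An object $I\in\operatorname{Ind}\mathrm{DN}(X)$ is an injective object of the heart if and only if $\operatorname{Hom}(M,I[n])=0$ for all $M\in\mathcal N(X)$ and $n\ne0$.*
2. *For such $I$, the motive $\rho_*I$ is flabby, and the counit $\rho\rho_*I\to I$ is an isomorphism on $H^n$ for $n\ge0$.*

*Proof.* (1) Let $I$ be injective and $n>0$. A map $M\to I[n]$ factors through a Yoneda class $M\to N[n]$ with $N\in\mathcal N(X)$. This class is killed by a monomorphism $N\to N'$, and $N\to I$ extends to $N'$. So the map is zero.

Conversely, the vanishing implies that $I$ lies in degrees $\ge0$ for the t-structure, and that $\operatorname{Hom}(-,H^0I)$ is exact on $\mathcal N(X)$. By Baer's criterion, $H^0I$ is injective. Testing against the generators $M[n]$ shows that $H^0I\to I$ is an equivalence.

(2) By (1), $\operatorname{Hom}(A,\rho_*I)=\operatorname{Hom}(hA,I)$ for compact $A$. So $\rho_*I$ is flabby, and it lies in degrees $\le0$ by §3.

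The same formula says that $y(\rho_*I)=q_*I$, where $q_*$ is right adjoint to the Gabriel quotient $q:\operatorname{Ind}\operatorname{mod}C(X)\to\operatorname{Ind}\mathcal N(X)$. Thus $H^0$ of the counit is the isomorphism $qq_*I\to I$. ∎

### Localization and generic points

Let $j:U\to X$ be open, with closed complement $i$. The functors $j_!,j^*,i^*,i_*$ on $C$ are t-exact after realization. They therefore induce exact functors on $\mathcal N$, with the same adjunctions, commuting with $\iota$. The usual identities, and exactness of $0\to j_!j^*\to\mathrm{id}\to i_*i^*\to0$, can be checked after $\iota$.

Applying these functors termwise to complexes gives a recollement on $\operatorname{Ind}\mathrm{DN}$. In particular, $\mathrm{DN}(X)=\mathrm{DN}(X_{\rm red})$.

Let $X$ be reduced, and let $\eta=\operatorname{Spec}K$ be a generic point. For $T=C,\mathrm{DN}$ or $D$, put $T_\eta=\operatorname{colim}T(U)$, where $U$ runs over the affine open neighbourhoods of $\eta$. By continuity, $C_\eta=C(K)$. We also have $\mathrm{DN}_\eta=\mathrm{DN}(K)$. Indeed, $\operatorname{mod}$ and $D^b$ commute with these filtered colimits, and a constructible sheaf vanishing at $\eta$ vanishes near $\eta$.

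The restriction $\eta^*:\operatorname{Ind}T(X)\to\operatorname{Ind}T_\eta$ has a right adjoint $\eta_*$, and $\eta_*\eta^*=\operatorname{colim}_Uj_*j^*$. Hence $R$ commutes with $\eta_*$, and there is a triangle
$$\operatorname{colim}_U i_*i^!M\to M\to\eta_*\eta^*M.\tag{5.1}$$

### Direct images

**Proposition 5.2.** *Let $f:X\to Y$ be of finite type, and put $g_*=f_*\eta_*$. The exchange map $\iota g_*\to g_*\iota$ is an equivalence on $\operatorname{Ind}\mathrm{DN}(K)$.*

*Proof.* **An injective algebra.** Let $\omega$ be the stalk functor at $\bar\eta$. It takes values in complexes of modules over a finite product of fields $\Lambda$. Put $O=\omega_*\Lambda$, where $\omega_*$ is the right adjoint. This is a commutative algebra in $\operatorname{Ind}\mathrm{DN}(K)$.

By Lemma 5.1(1), $O$ is an injective object of the heart. Every object of $\mathcal N(K)$ embeds in a finite power of $O$. Since the heart is locally noetherian, every injective is a retract of a sum of copies of $O$.

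For $M\in\mathcal N(K)$, the functor $\operatorname{Hom}(-,O\otimes M)=\operatorname{Hom}(-\otimes M^\vee,O)$ is exact. So $O\otimes M$ is injective. The same follows for ind-objects $M$, because filtered colimits of injectives are injective in a locally noetherian category.

Put $B=\rho\rho_*O$. This is an algebra. By Lemma 5.1(2), $H^0B\cong O$ and $H^qB=0$ for $q>0$. Each $H^qB$ is a unital $H^0B$-module, hence a retract of $O\otimes H^qB$. So all $H^qB$ are injective.

**Injectives have acyclic realization.** By (I2), $g_*$ has finite cohomological amplitude on $\operatorname{Ind}D_\eta$. There is therefore a convergent spectral sequence
$$E_2^{p,q}=H^p(g_*\iota H^qB)\Longrightarrow H^{p+q}(g_*\iota B).$$
Since $R$ commutes with $g_*$, we have $g_*\iota B=R(g_*\rho_*O)$. The motive $g_*\rho_*O$ is flabby. By §3, the abutment vanishes in positive degrees.

Suppose that $H^p(g_*\iota O)\ne0$ for some $p>0$, and take $p$ maximal. As all $H^qB$ are injective, every column to the right of $p$ vanishes. The rows $q>0$ also vanish. So $E_2^{p,0}\neq0$ survives to the abutment, a contradiction.

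Thus $g_*\iota I$ lies in the heart for every injective $I$. The spectral sequence degenerates, and $g_*\iota B\to g_*\iota O$ is an isomorphism on $H^0$.

**The exchange map.** Consider the commutative square
$$\begin{array}{ccc}\iota\rho\rho_*g_*O&\xrightarrow{\ \sim\ }&g_*\iota\rho\rho_*O\\ \downarrow&&\downarrow\\ \iota g_*O&\longrightarrow&g_*\iota O .\end{array}$$
The right arrow is an isomorphism on $H^0$, as just shown. The left adjoint of $g_*$ is t-exact, so $g_*O$ is an injective object of the heart by Lemma 5.1(1). The left arrow is therefore an isomorphism on $H^0$ by Lemma 5.1(2). Both bottom objects lie in the heart, so the bottom arrow is an equivalence.

Let $\Psi(M)$ be the cofibre of $\iota g_*M\to g_*\iota M$. We have shown that $\Psi$ vanishes on injectives. For all $M$ in the heart, $\Psi(M)\in(\operatorname{Ind}D(Y))^{\ge-1}$. An exact sequence $0\to M\to I\to M'\to0$ with $I$ injective gives $\Psi(M)\simeq\Psi(M')[-1]$. Iterating and using right completeness, we get $\Psi(M)=0$. The general case follows by shifts, extensions and filtered colimits. ∎

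**Proposition 5.3.** *For $f:X\to Y$ of finite type, $f_*$ takes $\mathrm{DN}(X)$ to $\mathrm{DN}(Y)$ and commutes with $\iota$ and $\rho$.*

*Proof.* We prove $\iota f_*\simeq f_*\iota$ on $\operatorname{Ind}\mathrm{DN}(X)$ by noetherian induction on $X$, which we may assume reduced. By (5.1), it suffices to treat objects $i_*N$ and $\eta_*N$. For the first, use the induction hypothesis for $fi$. For the second, use Proposition 5.2 for $f$ and for $\mathrm{id}_X$.

If $M\in\mathrm{DN}(X)$, then $f_*M$ is bounded below, and its realization lies in $D(Y)$. So it has finitely many nonzero cohomology objects, all in $\mathcal N(Y)$. Hence $f_*M\in\mathrm{DN}(Y)$.

Finally, $\rho f_*\to f_*\rho$ is an equivalence on $C(X)$, since it becomes one after $\iota$. ∎

### Proof of Theorem A(2)

**Internal Homs.** For a closed immersion $i$, we have $i^!=\operatorname{fib}(i^*\to i^*j_*j^*)$. So $i^!$ preserves $\mathrm{DN}$ and commutes with $\iota$.

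By Proposition 4.1 and the equality $\mathrm{DN}_\eta=\mathrm{DN}(K)$, each object is dualizable on a nonempty open subset. By noetherian induction, $\mathrm{DN}(X)$ is generated under extensions by objects $a_!L$, with $a$ a locally closed immersion and $L$ dualizable. For these,
$$(-)\otimes a_!L\simeq a_!\bigl(a^*(-)\otimes L\bigr).$$
Each of $a^*$, $(-)\otimes L$ and $a_!$ has a right adjoint that preserves $\mathrm{DN}$ and commutes with $\iota$. Hence the same holds for $(-)\otimes M$, for every $M\in\mathrm{DN}(X)$. This gives $\underline{\operatorname{Hom}}$.

**Smooth morphisms.** Let $f:X\to Y$ be smooth of pure relative dimension $d$. Write $f=pj$ with $p$ proper and $j$ open, and put $F=p_*j_!(-)(d)[2d]$. This functor commutes with $\rho$ and $\iota$. The projection formula $FM\otimes N\simeq F(M\otimes f^*N)$ holds by conservativity.

The image under $\rho$ of the motivic trace $F\mathbf 1\to\mathbf 1$ gives a transformation $\epsilon:Ff^*\to\mathrm{id}$. The composite
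$$FM\otimes f_*\underline{\operatorname{Hom}}(M,f^*N)\simeq F\bigl(M\otimes f^*f_*\underline{\operatorname{Hom}}(M,f^*N)\bigr)\to Ff^*N\xrightarrow{\epsilon}N$$
defines a map
$$f_*\underline{\operatorname{Hom}}(M,f^*N)\to\underline{\operatorname{Hom}}(FM,N).$$
Its realization is an equivalence by Poincaré duality, so it is an equivalence. Taking maps from $\mathbf 1$ shows that $F$ is left adjoint to $f^*$, with counit $\epsilon$. Thus $f_\sharp=F$ exists and commutes with $\iota$.

**The axioms.** Smooth base change, the smooth projection formula and $\mathbb A^1$-invariance each assert that a canonical map is invertible. They hold in $D$, hence in $\mathrm{DN}$. Localization was proved above. The Tate object is invertible because it is the image of the motivic Tate object under $\rho$. So $\mathrm{DN}$ is a coefficient system.

**Exceptional functors.** By [Ay07] and [CD19, Thm. 2.4.50], $\operatorname{Ind}\mathrm{DN}$ now has functors $f_!\dashv f^!$ with the usual formulas. For a compactification $f=pj$ we have $f_!=p_*j_!$. So $f_!$ preserves $\mathrm{DN}$ and commutes with $\iota$.

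The same two assertions for $f^!$ are Zariski local on source and target. They therefore reduce to closed immersions, treated above, and to smooth morphisms, where $f^!=f^*(d)[2d]$.

Thus $\iota$ commutes with all six operations. Since $R=\iota\rho$ does too and $\iota$ is conservative, so does $\rho$. ∎

## 6. Perverse motives

Let $X$ be excellent with dimension function $\delta$. We prove Theorem A(3).

**The t-structure.** Define ${}^p\mathrm{DN}^{\le0}$ and ${}^p\mathrm{DN}^{\ge0}$ as the inverse images of ${}^pD^{\le0}$ and ${}^pD^{\ge0}$ under $\iota$. We show by noetherian induction that they form a t-structure.

Assume $X$ reduced, and let $U$ be a regular irreducible open subset with generic point $\eta$. Glue the standard t-structure on $\mathrm{DN}(U)$, shifted by $\delta(\eta)$, to the perverse t-structure on the complement [BBD, 1.4.10]. The truncations of this glued t-structure preserve the objects whose realization is lisse on $U$. By (I4), on such objects its two halves agree with ours. Any two objects are lisse on some such $U$, so the axioms follow.

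Let $\mathcal P(X)$ be the heart. The universal property of $\mathcal M(X)$, applied to ${}^pH^0\rho$, gives a faithful exact functor $\theta:\mathcal M(X)\to\mathcal P(X)$.

**Lemma 6.1.** *Let $J\in\operatorname{Ind}\mathrm{DN}(X)$ satisfy $\operatorname{Hom}(M,J[n])=0$ for all $M\in\mathcal P(X)$ and $n\ne0$. Put $\Phi(J)=\operatorname{fib}(\rho\rho_*J\to J)$. Then*
$${}^pH^nJ=0\quad(n>0),\qquad{}^pH^n\Phi(J)=0\quad(n\ge0).$$

*Proof.* The functor $\Phi$ is exact and commutes with filtered colimits, with $i_*$ and with $\eta_*$. We use noetherian induction and (5.1).

Since $i_*$ is perverse t-exact, $i^!J$ satisfies the hypothesis on the closed subscheme. So $i_*i^!J$ satisfies the conclusion, and so does the first term of (5.1).

Let $M\in\mathcal N(K)$. Spread it out to a lisse object $M_U$ on small regular affine neighbourhoods $U$ of $\eta$. Then
$$\operatorname{Hom}(M[\delta(\eta)],\eta^*J[n])=\operatorname{colim}_U\operatorname{Hom}(j_!M_U[\delta(\eta)],J[n]).$$
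This vanishes for $n\ne0$, because $j_!M_U[\delta(\eta)]$ is perverse by (I4).

By Lemma 5.1, $\eta^*J=I[\delta(\eta)]$ with $I$ injective, and $H^n\Phi(I)=0$ for $n\ge0$. By (I4) again, $\eta_*(-)[\delta(\eta)]$ is t-exact from the standard to the perverse t-structure. So $\eta_*\eta^*J$ satisfies the conclusion, and hence so does $J$. ∎

Let $I$ be injective in $\operatorname{Ind}\mathcal P(X)$. By Brown representability, the functor $\operatorname{Hom}({}^pH^0(-),I)$ on $\operatorname{Ind}\mathrm{DN}(X)$ is represented by an object $J$. This object is perversely $\ge0$, and ${}^pH^0J=I$. Lemma 6.1 gives $J=I$. Therefore
$$\operatorname{Hom}(M,I)=\operatorname{Hom}({}^pH^0M,I)\ \text{ for all }M,\qquad{}^pH^0\rho\rho_*I\xrightarrow{\ \sim\ }I.\tag{6.1}$$

**The derived category of the heart.** Take $M,N\in\mathcal P(X)$ and a map $M\to N[n]$ with $n>0$. Embed $N$ in an injective $I$. By (6.1), the composite $M\to I[n]$ is zero. By compactness of $M$, the original map is killed by a monomorphism $N\to N'$ in $\mathcal P(X)$. The effaceability criterion [BBD, 3.1.16] gives $D^b(\mathcal P(X))\simeq\mathrm{DN}(X)$.

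**The heart is $\mathcal M(X)$.** Let $q:\operatorname{Ind}\operatorname{mod}C(X)\to\operatorname{Ind}\mathcal M(X)$ be the Gabriel quotient. Write $q_*$ and $\theta_*$ for the right adjoints on ind-categories. For injective $I$, the first formula in (6.1) gives $q_*\theta_*I=y(\rho_*I)$. The second then shows that the counit
$$\theta\theta_*I=\theta qq_*\theta_*I={}^pH^0\rho\rho_*I\to I$$
is an isomorphism.

By left exactness, $\theta\theta_*\to\mathrm{id}$ is an isomorphism on all objects. Since $\theta$ is faithful and exact, it is conservative, so the unit is an isomorphism too. Thus $\theta$ is an equivalence on ind-categories. Passing to finitely presented objects gives $\mathcal M(X)\simeq\mathcal P(X)$. This completes the proof of Theorem A. ∎

## 7. Comparison and consequences

**Agreement in characteristic zero.** Suppose that $R$ factors through natural symmetric monoidal exact functors $C\xrightarrow{F}E\to D$. Suppose also that each $E(X)$ has a bounded t-structure for which $E(X)\to D(X)$ is t-exact and conservative.

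Then $H^*F$ factors through $\mathcal N^{\rm gr}$. This gives an exact tensor functor $\mathcal N\to E^\heartsuit$, and hence a t-exact symmetric monoidal functor $\Theta:\mathrm{DN}\to E$ over $D$, natural in $X$. The extensions of $\Theta\rho$ and $F$ to $\mathrm{DA}^b\to\widehat E$ agree on $\mathcal G$. By Lemma 4.2, $\Theta\rho\simeq F$.

Over a field of characteristic zero, take for $E$ the ∞-categorical form of the Ivorra–Morel–Terenzi formalism, with its constructible t-structure and realization functors [Tu]. Its perverse heart is $\mathcal M(X)$, independently of $\mathbb L$ [IM, Prop. 6.11], and ${}^pH^0F$ is the universal functor [Te, §5.4]. By Theorem A(3), $\Theta$ is an equivalence on perverse hearts. Both sides are the derived categories of these hearts, so $\Theta$ is an equivalence. It respects pullbacks and tensor products, which determine the six operations.

**Corollary 7.1.**

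1. *Absolute purity holds in $\mathrm{DN}$. If $a:X\to S$ is of finite type and $S$ is regular, then $a^!\mathbf 1$ is a dualizing object.*
2. *Let $\mathbb L=\{\ell\}$, and let $X$ be a connected $\mathbb Z[1/\ell]$-scheme. The objects of $\mathcal N(X)$ with lisse realization form a Tannakian category over the field $\operatorname{End}(\mathbf 1)\subset\mathbb Q_\ell$.*

*Proof.* (1) Absolute purity holds in $C$ [CD19, Thm. 14.4.1], and $\rho$ commutes with $i^!$. Biduality holds in $D$ [ILO, XVII], and can be checked after $\iota$.

(2) These objects form an abelian tensor subcategory. They are dualizable, because the map $\underline{\operatorname{Hom}}(M,\mathbf 1)\otimes M\to\underline{\operatorname{Hom}}(M,M)$ becomes invertible after $\iota$. Any geometric stalk is a faithful exact tensor functor on them. It embeds $\operatorname{End}(\mathbf 1)$ in $\mathbb Q_\ell$, and nonzero endomorphisms of $\mathbf 1$ are invertible by conservativity. ∎
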